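\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[headings]{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}\def\Q{\mathbb Q}
\def\BT{\mathbb T}\def\BP{\mathbb P}\def\BH{\mathbb H}
\def\CT{\mathcal T}\def\CN{\mathcal N}\def\CV{\mathcal V}\def\CP{\mathcal P}
\def\CR{\mathcal R}\def\CC{\mathcal C}\def\CS{\mathcal S}\def\CL{\mathcal L}
\def\CK{\mathcal K}\def\CF{\mathcal F}
\def\KD{K_\Delta}\def\JD{J_\Delta}
\def\ve{\varepsilon}\def\wt{\widetilde}\def\wh{\widehat}
\def\one{\mathbf 1}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
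\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\rate}{rate}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The 3D index and the volume of a fibered 3-manifold]{The 3D index and the volume of a fibered cusped hyperbolic 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a volume conjecture for the 3D index of Dimofte--Gaiotto--Gukov for every cusped hyperbolic 3-manifold $M$ that fibers over the circle. The index of a layered triangulation of $M$, evaluated at $q=e^{-1/\kappa}$, is asymptotic to a non-zero multiple of $\kappa^{-r/2}e^{-2i\kappa\Vol(M)}$ as $\kappa\to\infty$ along any ray of sufficiently small positive argument. Here $r$ is the number of cusps. Thus the index determines the volume, and its coefficients $a_n$ satisfy $\limsup n^{-1/2}\log|a_n|\ge 2\sqrt{\Vol(M)}$. No assumption is made on the shapes of the tetrahedra or on the character variety of $M$.
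\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The 3D index near $q=1$}

This paper shows that the 3D index of a fibered cusped hyperbolic 3-manifold determines its volume.

Dimofte--Gaiotto--Gukov \cite{DGG} attach to an ideal triangulation $\CT$ of an oriented cusped 3-manifold $M$ a family of $q$-series with integer coefficients, one for each class in $H_1(\partial M;\Z)$. Garoufalidis--Hodgson--Rubinstein--Segerman \cite{GHRS} proved that these series exist exactly when $\CT$ is 1-efficient, and used the Epstein--Penner decomposition to obtain an invariant $I_M$ of hyperbolic manifolds. They also computed, for several knots, the series $I_\CT(q)$ of the zero class. Its coefficients oscillate and grow rapidly.

In physics the index is a partition function of complex Chern--Simons theory, so its behaviour as $q\to1$ ought to be governed by the hyperbolic structure. Garoufalidis--Zagier \cite{GZ} studied this for the simplest knots. Hodgson--Kricker--Siejakowski \cite{HKS} and Garoufalidis--Wheeler \cite{GW} stated general conjectures for sums of the index over boundary classes, and tested them numerically. In the notation $q=e^{2\pi i\tau}$ of \cite{GW}, the predicted exponential factor is $e^{\Vol(M)/(\pi\tau)}$. We know of no earlier proof of such an asymptotic formula for the index on a general class of manifolds.

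\subsection{The volume conjecture for fibered manifolds}

Let $M$ be an oriented cusped hyperbolic 3-manifold that fibers over the circle, with $r$ cusps and volume $V$. Let $\CT$ be a layered triangulation of $M$, as in Section \ref{sub.trace}. It is 1-efficient, so $I_\CT(q)=\sum_{n\in\frac12\Z}a_nq^n$ is defined.

\begin{thm}\label{thm.main}
There are $\theta_0>0$ and constants $c_0\ne0,c_1,c_2,\dots$ such that, for every $\theta\in(0,\theta_0)$,
\[
I_\CT(e^{-1/\kappa})\;\sim\;\kappa^{-r/2}\,e^{-2i\kappa V}\,(c_0+c_1\kappa^{-1}+c_2\kappa^{-2}+\cdots),
\qquad \kappa=te^{i\theta},\quad t\to+\infty .
\]
In particular $\lim_{t\to\infty}t^{-1}\log|I_\CT(e^{-1/\kappa})|=2V\sin\theta$.
\end{thm}

\begin{cor}\label{cor.coeff}
The series $I_\CT$ determines the volume of $M$ and the number of its cusps, and
\[
\limsup_{n\to\infty}\frac{\log|a_n|}{\sqrt n}\ \ge\ 2\sqrt{V}.
\]
In particular $I_\CT$ has infinitely many non-zero coefficients.
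\end{cor}

\begin{rmk}
The theorem applies to the complement of every fibered hyperbolic knot or link. By virtual fibering \cite{Ag,Wi}, it applies to a finite cover of every cusped hyperbolic 3-manifold.
\end{rmk}

\begin{rmk}
The index is expected to be the same for all 1-efficient triangulations of $M$. We neither use nor prove this, and our theorem is about layered triangulations. When $\CT$ has a strict angle structure, $I_\CT$ is a coefficient of the topological invariant of Garoufalidis--Kashaev \cite{GK}. For once-punctured torus bundles we may take $\CT$ to be the Epstein--Penner decomposition \cite{Gu}, and then $I_\CT=I_M(0)$.

We expect the theorem to hold with $\theta_0=\pi/2$, but our proof needs $\theta$ to be small. We do not treat non-fibered manifolds, or the sums over boundary classes that appear in \cite{GW,HKS}.
\end{rmk}

\subsection{The method}

The index is a sum of oscillatory integrals whose critical points solve Thurston's gluing equations, and the complete structure contributes the series in Theorem \ref{thm.main}. The difficulty is to show that everything else is exponentially smaller. The volume function is not concave on the domain of integration. Moreover, there are contributions from degenerate tetrahedra which need not come from representations of $\pi_1M$, so volume rigidity does not bound them.

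We write $I_\CT$ as the trace of an operator $U$ attached to the monodromy, and split it as $U=U\Pi+H$, where $\Pi$ localises near the complete structure. There are then two steps. The trace of $U\Pi$ is found by the saddle point method. The trace of $H$ is bounded through its spectral radius, that is, through a high power $H^\ell$. This has the advantage that errors independent of $\ell$ do no harm. To bound $H^\ell$ we prove a maximum principle, which shows that its growth is controlled at generic points, where no tetrahedron degenerates. At those points a strong form of volume rigidity gives a loss of volume proportional to $\ell$.

Several ingredients come from earlier work. The index of a once-punctured torus bundle was written as a trace by Gang--Koh--Lee--Park \cite{GKLP}. The two commuting quantum tori of Section \ref{sec.mut} appear in \cite{DGG} and, for cluster varieties, in Gaiotto--Teschner \cite{GT}. Section \ref{sec.gap} adapts the smearing argument of Gromov and Thurston \cite{Th}, in the form given by Bucher--Burger--Iozzi \cite{BBI}. We use coherent states as in Sj\"ostrand \cite{Sj}, limits of maxima as in the theory of viscosity solutions \cite{CIL}, the contact sets of Alexandrov--Bakelman--Pucci \cite{CC}, and an escape function as in Faure--Roy--Sj\"ostrand \cite{FRS}.

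\subsection{Plan of the paper}

Section \ref{sec.def} defines $U$, $\Pi$ and $H$, and reduces our results to Theorems \ref{thm.rem} and \ref{thm.geo}.

Section \ref{sec.gap} proves the volume estimate.

Section \ref{sec.mut} gives the $q$-difference equations satisfied by products of flips, and Section \ref{sec.max} deduces the maximum principle from them.

Sections \ref{sec.power} and \ref{sec.trace} bound $H^\ell$ and then the trace of $H$, which proves Theorem \ref{thm.rem}.

Section \ref{sec.geo} computes the contribution of the complete structure, which proves Theorem \ref{thm.geo}.

\section{Definitions}\label{sec.def}

Throughout, $\kappa=te^{i\theta}$ with $t\ge1$ and $0<\theta\le\pi/4$, and $q^{1/2}=e^{-1/(2\kappa)}$. The letters $c,C$ denote positive constants independent of $t$ and $\theta$, which may change from line to line. We write $\BT=\R/2\pi\Z$, and $D$ for the Bloch--Wigner dilogarithm. Operator norms are taken on $\ell^2$ unless we say otherwise.

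\begin{defn}
The \emph{rate} and the \emph{slope} of a quantity $F(t,\theta)$ are
\[
\rate_\theta F=\limsup_{t\to\infty}t^{-1}\log|F|,\qquad [F]=\limsup_{\theta\to0}\theta^{-1}\rate_\theta F .
\]
We call $F$ \emph{negligible} if $\rate_\theta F\le-c$ for all small $\theta$.
\end{defn}

Powers of $t$ do not affect rates. A negligible quantity times one of finite slope is negligible.

\subsection{The index as a trace}\label{sub.trace}

Let $\Sigma$ be the fiber of $M$ and $\varphi$ the monodromy, which is pseudo-Anosov. Choose an ideal triangulation $\tau_0$ of $\Sigma$, with $E$ edges, and a sequence of $N$ flips from $\tau_0$ to $\varphi(\tau_0)$ in which no triangle is self-folded. Such sequences exist \cite[Prop.~2.7]{LF}. Attaching one tetrahedron for each flip gives the \emph{layered triangulation} $\CT$. It is taut, hence 1-efficient \cite[Thm.~1.5]{GHRS}. We refer to $\tau_j=\varphi^j(\tau_0)$ as \emph{level $j$}, and use $\varphi^j$ to label its edges.

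By \cite[\S4.7]{GHRS},
\[
I_\CT(q)=\sum_k q^{\sum_ik_i}\prod_{j=1}^N\JD(a_j,b_j,c_j).
\]
Here $k$ runs over the integer weights on the edges of $\CT$, modulo those in the real span of the incidence vectors of the cusps. The numbers $a_j,b_j,c_j$ are the total weights of the three pairs of opposite edges of the $j$th tetrahedron, and $\JD$ is the symmetric tetrahedron index. Put
\[
\KD(c-b,a-b)=(-q^{1/2})^a\JD(a,b,c).
\]
We need two formulas for this function \cite[\S2]{GHHR}. If the triple $(n,0,m)$, arranged in decreasing order, is $(\nu+a,\nu+b,\nu)$, then
\begin{equation}\label{eq.series}
\KD(m,n)=(-q^{1/2})^{n-\nu}\sum_{l\ge0}(-1)^l\,\frac{q^{(l(l+1)+(2l+b)a)/2}}{(q)_l\,(q)_{l+b}} .
\end{equation}
With $x=q^{m/2}\zeta$ and $\wt x=q^{m/2}\zeta^{-1}$, we also have
\begin{equation}\label{eq.gen}
\Psi(m,\zeta):=\sum_n\KD(m,n)\zeta^n=\frac{(-q^{1/2}\wt x;q)_\infty}{(-q^{1/2}x;q)_\infty}=\zeta^m\Psi(-m,\zeta).
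\end{equation}

Let $B$ be the exchange matrix of a triangulation of $\Sigma$ \cite{FST}. The column of a flipped edge $e$ is $b=b^+-b^-$, where $b^\pm$ count the two pairs of opposite sides of the quadrilateral around $e$. The \emph{flip operator} $W$ on $\ell^2(\Z^E)$ has entries
\begin{equation}\label{eq.W}
W(k',k)=\KD(b\cdot k,\ k_e+k'_e-b^-\cdot k)\quad\text{if $k'_i=k_i$ for all $i\neq e$},
\end{equation}
and zero otherwise. Let $U$ be the product of the $N$ flip operators, followed by the relabelling of edges.

Call a vector in $\R^E$ \emph{peripheral} if its value on each edge is $x_u+x_{u'}$, where $u,u'$ are the ends of the edge and $x$ is a real function on the punctures. These vectors form the kernel of $B$. Let $\CP$ be the lattice of integral peripheral vectors. Then $U(k'+\varphi v,k+v)=U(k',k)$ for $v\in\CP$, where $\varphi$ acts by relabelling the punctures. For any matrix $K$ with this symmetry put
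\[
\Tr_0K=\sum_{k\in\Z^E/\CP^\varphi}K(k,k).
\]
Every edge of $\CT$ is the top edge of one tetrahedron and the bottom edge of one tetrahedron. If $a_j$ denotes the weight of the top and bottom edges, then $q^{\sum k_i}=\prod_j(-q^{1/2})^{a_j}$. Hence
\begin{equation}\label{eq.trace}
I_\CT(q)=\Tr_0U .
\end{equation}

Since $|(q)_l|\ge e^{-Ct}$, formula \eqref{eq.series} gives $|\KD(m,n)|\le e^{Ct}|q|^{|n-\min(0,m)|/2}$. So a product $K$ of flip operators satisfies
\begin{equation}\label{eq.decay}
|K(k',k)|\le\exp\bigl(Ct-c\,|k'-\Phi_Kk|/t\bigr),
\end{equation}
where $\Phi_K$ is the composition of the tropical flips $k'_e=\min(b^+\cdot k,b^-\cdot k)-k_e$. The quotient of $\R^E$ by the peripheral vectors is the space of compactly supported measured laminations, and $\Phi=\Phi_U$ induces the action of the monodromy on it \cite[\S12]{FG}. In particular $\Phi$ fixes only the span of $\CP^\varphi$, and \eqref{eq.trace} converges absolutely.

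\begin{lemma}\label{lem.norm}
$\|W\|\le e^{C\theta t}$.
\end{lemma}

\begin{proof}
Up to a permutation of the lattice, $W$ is the Fourier multiplier $\Psi(b\cdot k,e^{i\alpha_e})$ in the variable $k_e$. By \eqref{eq.gen} we may assume that $m=b\cdot k\ge0$. For $|\zeta|=1$, the modulus of $\Psi$ is the product over $l\ge0$ of $|1+\bar z_l\zeta|/|1+z_l\zeta|$, where $z_l=q^{l+(m+1)/2}$. Its logarithm is at most $\sum_l|z_l-\bar z_l|/(1-|z_l|)\le C\theta t$.
\end{proof}

\subsection{Shear coordinates}

Write $M=\Gamma\backslash\BH^3$, and let $\CC\subset\BP^1$ be the set of parabolic fixed points of $\Gamma$. This is also the set of punctures of the universal cover of $\Sigma$. A \emph{framed local system} is a representation $\rho\colon\pi_1\Sigma\to\mathrm{PSL}_2(\C)$ together with a $\rho$-equivariant map $f\colon\CC\to\BP^1$. These form an algebraic variety $\CR$. Let $\CR_j$ be the Zariski open set on which $f$ separates the two ends of every edge of $\tau_j$.

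The cross-ratios of the edges of $\tau_j$ give \emph{shear coordinates} $y^{(j)}\in(\C^*)^E$, which parametrise $\CR_j$ up to conjugation \cite{FG}. A flip at $e$ is \emph{regular} at $y$ if $y_e\ne-1$. In that case the tetrahedron of the flip has shape $-y_e$, and the new coordinates are given by cluster mutation. If all $N$ flips of a period are regular, let $v(y)$ be the sum of the $N$ volumes $D(-y_e)$.

The complete hyperbolic structure, with $f$ the inclusion, gives a point $y^*$ at which all flips are regular and which is the same at every level. We have $v(y^*)=\pm V$ \cite{NY}. After complex conjugation if necessary, $v(y^*)=V$.

\subsection{The two parts of the trace}

By a \emph{smoothed cutoff} $\chi_O$ we mean the convolution of the indicator function of a set $O$ with a Gaussian of variance $1/t$. Let $O\subset\R^E$ and $O'\subset\BT^E$ be small open balls, centred so that
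\[
\CN=\{y:\ -2\log|y|\in O,\ -\arg y\in O'\}
\]
is a neighbourhood of $y^*$. Define
\[
\Pi=\chi_{O'}(\alpha)\,\chi_O(B^Tk/t),\qquad H=U(1-\Pi),
\]
where $\chi_{O'}(\alpha)$ is the operator that multiplies $e^{i\alpha\cdot k}$ by $\chi_{O'}(\alpha)$. Then $\|\Pi\|\le1$. The entry $\Pi(k',k)$ depends only on $k'-k$ and $B^Tk$, and
\begin{equation}\label{eq.Pi}
|\Pi(k',k)|\le\exp\bigl(Ct-c(|k'-k|^2+|B^Tk|^2)/t\bigr).
\end{equation}
So \eqref{eq.decay} also holds for products that contain factors $\Pi$.

\begin{thm}\label{thm.rem}
If $\CN$ is small enough, then $[\Tr_0H]<2V$.
\end{thm}

\begin{thm}\label{thm.geo}
If $\CN$ is small enough, then for all small $\theta$ the function $\Tr_0(U\Pi)$ has an asymptotic expansion as in Theorem \ref{thm.main}, with $c_0\ne0$.
\end{thm}

Theorem \ref{thm.main} follows from these two theorems and \eqref{eq.trace}.

\begin{proof}[Proof of Corollary \ref{cor.coeff}]
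The first claim is immediate. Suppose that $|a_n|\le Ce^{\beta\sqrt n}$ with $\beta>0$. Then $I_\CT(e^{-1/\kappa})$ has exponential type in closed subsectors of $\re\kappa>0$, and its indicator $h(\theta)=\rate_\theta I_\CT$ is at most $\beta^2/(4\cos\theta)$. The indicator is trigonometrically convex \cite[Lecture 8]{Le}, and it equals $2V\sin\theta$ on $(0,\theta_0)$. Hence $h(\pi/4)\ge2V\sin(\pi/4)$, and so $\beta^2\ge4V$.
\end{proof}

\section{A volume gap}\label{sec.gap}

\begin{prop}\label{prop.gap}
Let $\CN'$ be an open neighbourhood of $y^*$. There are $c,C>0$ such that
\[
\sum_{j=0}^{\ell-1}v(y^{(j)})\le(V-c)\ell+C
\]
for every $\ell$ and every framed local system with $f$ injective and $y^{(j)}\notin\CN'$ for $0\le j<\ell$.
\end{prop}

\begin{proof}
\emph{Step 1: an invariant measure.}
Let $\xi_0,\dots,\xi_3$ be the vertices $\infty,0,1,e^{\pm i\pi/3}$ of a positively oriented regular ideal tetrahedron. For a framed local system with $f$ injective, and a triple $\delta$ of distinct points of $\CC$, let $f_\delta$ be $f$ followed by the M\"obius map taking $f(\delta)$ to $(\xi_0,\xi_1,\xi_2)$. Let $\Omega$ be the closure of the set of families $(f_\delta)_\delta$ under pointwise convergence. It is a compact metrisable $\Gamma$-space. Two properties pass to every $\omega=(\omega_\delta)\in\Omega$:
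\begin{enumerate}
\item[(a)] $\omega$ is fixed by $\pi_1\Sigma$;
\item[(b)] if $\omega_\delta$ is injective on $\delta'$, then $\omega_{\delta'}$ is $\omega_\delta$ followed by a M\"obius map.
\end{enumerate}
For four distinct points $(\delta,x)$ of $\CC$, let $\vol_\omega(\delta,x)$ be the signed volume of the ideal tetrahedron $(\xi_0,\xi_1,\xi_2,\omega_\delta(x))$, and let $\vol_\omega$ vanish on other quadruples. This is continuous in $\omega$. So it is an alternating cocycle on $\CC^4$, bounded by the volume $v_3$ of the regular ideal tetrahedron.

Suppose that the proposition fails. Then there are orbit segments avoiding $\CN'$ whose lengths tend to infinity and whose average volumes tend to a limit that is at least $V$. A weak limit of the uniform measures on these segments is a $\Gamma$-invariant probability measure $\mu$ on $\Omega$. It gives no mass to the complete structure. The $\Gamma$-invariant cocycle $\beta=\int\vol_\omega\,d\mu$ has total value $\lambda V$ on the tetrahedra of $\CT$, with $\lambda\ge1$. We will show that $\mu$ is concentrated at the complete structure, which is a contradiction.

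\emph{Step 2: smearing.}
Let $G=\mathrm{PSL}_2(\C)$. Choose a $\Gamma$-equivariant Borel map $\pi\colon\BH^3\to\CC$ that sends a horoball at each $x\in\CC$ to $x$. The transfer of $\beta$ is
\[
\bar\beta(z_0,\dots,z_3)=\int_{\Gamma\backslash G}\beta(\pi gz_0,\dots,\pi gz_3)\,dg ,
\]
where $dg$ has total mass one. Transfer is compatible with evaluation on the relative fundamental class \cite[\S3.2]{BBI}. That is, $\bar\beta$ differs from $\lambda$ times the volume cocycle of $\BH^3$ by the coboundary of a $G$-invariant cochain, which we may take to be alternating. Such a cochain vanishes on isosceles triangles, because a rotation exchanges two of their vertices.

Let $z_i(a)$ be the point at distance $a$ on the ray from the centre of the regular tetrahedron to $\xi_i$. Take three of the four points at distance $a$ and the other at distance $a'$. All faces of this simplex are isosceles, and its volume tends to $v_3$ as $a,a'\to\infty$. Hence $\vol_\omega$ of its image under $\pi g$ tends to $v_3$ in probability on $\Gamma\backslash(\Omega\times G)$. Only the regular ideal tetrahedron has volume $v_3$, so the shape of the image tends in probability to the regular shape.

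\emph{Step 3: boundary values.}
All limits in this step are in probability. Let $F_a(\omega,g)=\omega_\delta$, where $\delta=(\pi gz_i(a))_{i=0,1,2}$. By Step 2 and (b), we have $F_a(\pi gz_i(a'))\to\xi_i$ as $a,a'\to\infty$, first for $i=3$ and then for the other $i$. By (b) again, $F_a$ and $F_{a'}$ differ by a M\"obius map that tends to the identity. So $F_a$ converges, uniformly on $\CC$, to a map $F(\omega,g)\colon\CC\to\BP^1$.

Call $\xi\in\BP^1$ \emph{good} if $F(\omega,g)(\pi gz)\to\xi$ as $z$ tends to $\xi$ along a geodesic ray. The choice of ray does not matter, because the probability that $\pi gz\ne\pi gz'$ tends to zero with the distance from $z$ to $z'$. The points $\xi_0,\dots,\xi_3$ are good. If $h\in G$ takes $\xi_0,\xi_1,\xi_2$ to good points, then (b) gives
\begin{equation}\label{eq.F}
F(\omega,gh)=h^{-1}F(\omega,g)\quad\text{almost surely},
\end{equation}
and it follows that $h$ takes every good point to a good point. So if three vertices of a regular ideal tetrahedron are good, the fourth is good too. Therefore the vertices of the regular tessellation, which are the points of $\BP^1(\Q(\sqrt{-3}))$, are all good.

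\emph{Step 4: conclusion.}
We now know \eqref{eq.F} for all $h$ in the dense subgroup $\mathrm{PGL}_2(\Q(\sqrt{-3}))$ of $G$. So the measurable function $g\mapsto gF(\omega,g)$ is almost everywhere equal to a constant $F_\omega$. By (a), we have $F_\omega(\gamma x)=\gamma F_\omega(x)$ for $\gamma\in\pi_1\Sigma$. Each $x\in\CC$ is the only fixed point of some element of $\pi_1\Sigma$, so $F_\omega(x)=x$. Thus almost every $\omega$ has the cross-ratios of the complete structure.
\end{proof}

\section{Flips as quantum mutations}\label{sec.mut}

\subsection{Difference equations}

We add $E$ frozen weights, and put $d=2E$. At level $0$ let
\[
\wt B=\begin{pmatrix}B\\ I\end{pmatrix},\qquad \Lambda=\begin{pmatrix}0&I\\-I&B\end{pmatrix}.
\]
The matrix $\Lambda$ is skew and unimodular, and it takes the $e$th column of $\wt B$ to the unit vector $\one_e$. Mutate $\wt B$ along the bi-infinite periodic sequence of flips. For a flip at $e$ with column $b=b^+-b^-\in\Z^d$, let $L$ be the linear involution that replaces $k_e$ by $b^-\cdot k-k_e$, and replace $\Lambda$ by $L\Lambda L^T$. The relation between $\Lambda$ and $\wt B$ is preserved \cite[\S3]{BZ}.

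Formula \eqref{eq.W} now defines flip operators on $\ell^2(\Z^d)$. Let $U_{ij}$ be their product from level $i$ to level $j$. Define $\Pi_j$ as before, using the matrix $\wt B$ of level $j$, and put
\[
H_{ij}=U_{j-1,j}(1-\Pi_{j-1})\cdots U_{i,i+1}(1-\Pi_i).
\]
These operators preserve the frozen weights. Where those weights vanish, $U_{ij}$ and $H_{ij}$ restrict to $U^{j-i}$ and $H^{j-i}$. Lemma \ref{lem.norm} and \eqref{eq.decay} remain true.

For $a\in\Z^d$ define
\[
(A^af)(k)=q^{a\cdot k/2}f(k-\Lambda a),\qquad(\wt A^af)(k)=q^{a\cdot k/2}f(k+\Lambda a),
\]
and write $A_i=A^{\one_i}$. Then $A^aA^{a'}=q^{a\cdot\Lambda a'/2}A^{a+a'}$. The $\wt A^a$ satisfy the same relations with $q^{-1}$ in place of $q$, and they commute with the $A^a$. By \eqref{eq.gen},
\[
W=L^*\,(-q^{1/2}A^b;q)_\infty\big/(-q^{1/2}\wt A^b;q)_\infty .
\]
Let primes denote operators after the flip. The identity $(z;q)_\infty=(1-z)(qz;q)_\infty$ gives the matrix identities
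\begin{equation}\label{eq.exch}
A'_eW=W\bigl(A^{b^+-\one_e}+A^{b^--\one_e}\bigr),\qquad A'_iW=WA_i\quad(i\ne e),
\end{equation}
and the same identities for $\wt A$. These are the exchange relations of a quantum cluster algebra. By the quantum Laurent phenomenon \cite[Cor.~5.2]{BZ}, each element $P$ of this algebra is a Laurent polynomial $P^{(j)}$ in the variables of level $j$, with coefficients in $\Z[q^{\pm1/2}]$. Since the $A^a$ are unbounded, composing the identities \eqref{eq.exch} needs an argument.

\begin{lemma}\label{lem.rel}
Let $\CS_j$ be the space of functions $f$ with $P^{(j)}f\in\ell^1$ for all $P$. Then $U_{ij}\CS_i\subset\CS_j$, and $P^{(j)}U_{ij}f=U_{ij}P^{(i)}f$ for $f\in\CS_i$. The same holds with $\wt A$ in place of $A$.
\end{lemma}

\begin{proof}
It suffices to treat one flip. Let $Y$ be the new variable, and let $f\in\ell^1$. For fixed $k'$ we have $W(k',k)=O(|q|^{k_e/2})$. So the sums that arise on applying \eqref{eq.exch} to $f$ converge absolutely, and $YWf=WYf$.

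Given $P$, choose $n$ such that $Y^nP$ is a polynomial in $Y$ whose coefficients are Laurent polynomials in the unchanged variables. For $f\in\CS$ we obtain $Y^nPWf=WY^nPf=Y^nWPf$. After the flip, $Y$ is an invertible operator, so $PWf=WPf$. This lies in $\ell^1$ by \eqref{eq.decay}.
\end{proof}

\subsection{The classical limit}\label{sub.classical}

Identify $p=(s,\alpha)\in\R^d\times\BT^d$ with the point $e^Z$ of the cluster torus $(\C^*)^d$, where $Z=-s/2+i\Lambda\alpha$. Its shear coordinates are $y_e(p)=e^{b\cdot Z}=e^{-b\cdot s/2-i\alpha_e}$, where $b$ is the $e$th column of $\wt B$.

A point $p$ of level $i$ is \emph{finite at level $j$} if no cluster variable of level $j$ vanishes at $p$. It then defines a point $p^{(j)}$ of that level. The pairs $(p^{(j)},p)$ form a smooth, connected, closed subvariety $\CV=\CV_{ij}$ of $(\C^*)^{2d}$, of dimension $d$ and defined over $\R$. A point of $\CV$ is \emph{regular} if all the flips between the two levels are regular. The other points lie in a proper subvariety.

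Put $\langle Z_1,Z_2\rangle=Z_1\cdot\Lambda^{-1}Z_2$. A flip takes $Z$ to $L(Z-\log(1+y_e)\one_e)$. So it changes the pairing of two variations $\delta_1Z$ and $\delta_2Z$ by
\[
\delta_1\log(1+y_e)\,\delta_2\log y_e-\delta_1\log y_e\,\delta_2\log(1+y_e).
\]
The same formula holds for real parts, imaginary parts and conjugates of variations. On the product of the two tori we use the matrix $\Lambda=\Lambda_j\oplus(-\Lambda_i)$. There are three consequences.
\begin{enumerate}
\item[(V1)] $\CV$ is Lagrangian for $\langle\ ,\ \rangle$.
\item[(V2)] The Hermitian form $\lambda(\delta Z)=\im\langle\delta Z,\overline{\delta Z}\rangle$ on $\CV$ is a sum over the flips of terms $2\im(y_e)\,|\delta y_e|^2/|y_e(1+y_e)|^2$.
\item[(V3)] The total volume $v_{ij}=\sum D(-y_e)$ has differential $-\langle\re Z,d\im Z\rangle$, which is smooth on $\CV$. So $v_{ij}$ extends continuously from the regular points to all of $\CV$.
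\end{enumerate}

\subsection{Coherent states}

For $p=(s,\alpha)$ let $g_p(k)=\exp(-|k-ts|^2/(2t)+i\alpha\cdot k)$. Up to a constant and a power of $t$, the identity operator is $\int g_p\,(g_p,\cdot)\,dp$.

Regard a matrix $K$ from level $i$ to level $j$ as a function on $\Z^{2d}$, and put $\wh K(p)=(g_p,K)$ for $p\in\R^{2d}\times\BT^{2d}$. With $\Lambda=\Lambda_j\oplus(-\Lambda_i)$, a point $p$ corresponds to a pair $(p_2,p_1)$ of points of the two tori, and $\wh K(p)=(g_{p_2},Kg_{p_1})$. The operator $K\mapsto P^{(j)}K-KP^{(i)}$ is a Laurent polynomial in the operators $A^a$ of $\Z^{2d}$. We call it the \emph{relation} of $P$. There is a second relation, with $\wt A$ in place of $A$. Both annihilate $U_{ij}$, by Lemma \ref{lem.rel}. At $q=1$, the relations of the $d$ variables of level $j$ cut out $\CV$.

For $\xi\in\C^{2d}$ put
\begin{equation}\label{eq.Z}
S=s+\xi,\quad T=\alpha-i\xi,\quad Z(p,\xi)=-\tfrac12e^{-i\theta}S+i\Lambda T,\quad\wt Z(p,\xi)=-\tfrac12e^{-i\theta}S-i\Lambda T .
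\end{equation}
We identify the gradient of a real function $\psi(s,\alpha)$ with $\partial_s\psi+i\partial_\alpha\psi\in\C^{2d}$.

\begin{lemma}\label{lem.symbol}
Let $\psi$ have bounded second derivatives. Suppose that $|\wh K|e^{-t\psi}$ attains its maximum over a ball of fixed radius at the centre $p$, and let $\xi=\nabla\psi(p)$. Then, as $t\to\infty$ and uniformly in $p$,
\[
\wh{A^aK}(p)=(1+o(1))\,e^{a\cdot Z(p,\xi)}\wh K(p),\qquad\wh{\wt A^aK}(p)=(1+o(1))\,e^{a\cdot\wt Z(p,\xi)}\wh K(p).
\]
\end{lemma}

\begin{proof}
We have $\wh K=e^{-t|s|^2/2}F(w)$, where $w=s-i\alpha=S-iT$ and $F$ is entire. We may assume that $F\not\equiv0$. By hypothesis, the function $h\mapsto F(w+h/t)e^{-h\cdot S}/F(w)$ is bounded by $e^{C|h|^2/t}$ for $|h|\le ct$. It equals $1$ at $0$, so it tends to $1$ locally uniformly.

The operator $K(k)\mapsto e^{b\cdot k/t}K(k-n)$ replaces $F(w)$ by $e^{w\cdot n+O(1/t)}F(w+(b-n)/t)$. So it multiplies $\wh K(p)$ by $(1+o(1))e^{b\cdot S-in\cdot T}$. Now take $b=-e^{-i\theta}a/2$ and $n=\pm\Lambda a$.
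\end{proof}

The \emph{residual} of a relation $Q=\sum c_a(q)A^a$ at $p$ is
\[
\res_Q(p)=\Bigl|\sum c_a(1)e^{a\cdot Z}\Bigr|\Big/\sum|e^{a\cdot Z}|,\qquad Z=Z(p,0),
\]
where both sums run over the exponents that occur in $Q$.

\begin{lemma}\label{lem.ell}
$|\wh U_{ij}(p)|\le\exp\bigl(t(C\theta-c\res_Q(p)^2+o(1))\bigr)$, uniformly in $p$.
\end{lemma}

\begin{proof}
Lemma \ref{lem.norm} gives $|\wh U_{ij}|\le t^Ce^{C\theta t}$. Suppose that the value at $p$ is $e^{-at}$ times this bound. The function $p'\mapsto|\wh U_{ij}(p')|e^{-t|p'-p|^2}$ has a maximum at a point $p'$ within $\sqrt a$ of $p$, and there $|\xi|\le2\sqrt a$. By Lemma \ref{lem.symbol}, the residual computed with $Z(p',\xi)$ is $o(1)$. The residual is a Lipschitz function of $Z$, so $\res_Q(p)\le C\sqrt a+o(1)$.
\end{proof}

\begin{defn}
An operator $K$ \emph{carries $p$ to $p'$ with gain at most $\gamma$} if, for each $\ve>0$ and each neighbourhood $O_2$ of $p'$, there is a neighbourhood $O_1$ of $p$ such that
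\[
\Bigl[\sup_{p_1\in O_1}\|Kg_{p_1}\|\Bigr]\le\gamma+\ve\qquad\text{and}\qquad\sup_{p_1\in O_1,\ p_2\notin O_2}|(g_{p_2},Kg_{p_1})|\ \text{ is negligible.}
\]
\end{defn}

For our operators, \eqref{eq.decay} shows that only points $p_2$ with $|s_2|\le t^2$ affect the rates. So we may pass freely between norms and suprema of matrix coefficients, and gains add under composition. Lemma \ref{lem.ell} shows that $U_{ij}$ satisfies the second condition of the definition, with $p'=p^{(j)}$, whenever $p$ is finite at level $j$.

\begin{lemma}\label{lem.flip}
A flip that is regular at $p$ carries $p$ to its image with gain at most $2D(-y_e(p))$.
\end{lemma}

\begin{proof}
We must bound the multiplier $\Psi(m,e^{i\alpha_e})$ for $(m/t,\alpha_e)$ near its value at $p$, since the rest of $g_p$ is negligible. By the symmetry in \eqref{eq.gen} and $D(1/\bar z)=D(z)$, we may assume that $|y_e(p)|\le1$. As $y_e\ne-1$, Euler--Maclaurin summation gives, for small $\theta$,
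\begin{equation}\label{eq.EM}
\Psi=\exp\bigl(\kappa(\Li_2(-x)-\Li_2(-\wt x))\bigr)\,(1+O(1/\kappa)),
\end{equation}
with a complete expansion in $1/\kappa$. At $\theta=0$ we have $\wt x=y_e$ and $x=\bar y_e$, so the exponent is imaginary. Its derivative in $\theta$ at $0$ is
\[
2t\bigl(\im\Li_2(-y_e)+\log|y_e|\arg(1+y_e)\bigr)=2tD(-y_e).\qedhere
\]
\end{proof}

Finally, $\Pi_j$ is a superposition of products of Gaussians in $k$ and in $\alpha$. Gaussian integration gives
\begin{equation}\label{eq.Picoh}
|(g_{p'},\Pi_jg_p)|\le t^C\exp\bigl(-ct(|p-p'|^2+\operatorname{dist}(y(p),\CN)^2)\bigr),
\end{equation}
with distances measured in logarithmic coordinates. So $1-\Pi_j$ carries each point to itself with gain at most $0$. If $y(p)\in\CN$, then $(1-\Pi_j)g_{p_1}$ is negligible for $p_1$ near $p$.

\section{A maximum principle}\label{sec.max}

Fix two levels, and let $K=K(t,\theta)$ be a matrix between them with $\|K\|\le Ce^{C\theta t}$. Constants in this section may depend on the levels. We say that $K$ \emph{satisfies the relations up to slope $\gamma$} if there is $\theta_1>0$ such that
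\[
\rate_\theta\sup_{|k|\le Rt}|QK(k)|\le\gamma\theta\qquad\text{for all $\theta<\theta_1$ and all $R$},
\]
for both relations $Q$ of each variable of the upper level. For $K=U_{ij}$ we can take $\gamma=-\infty$.

For fixed $\theta$ define the upper semicontinuous function
\[
u(p)=\limsup_{t\to\infty,\ p'\to p}t^{-1}\log|\wh K(p')|\ \le\ C\theta .
\]
Let $\CL$ be the set of pairs $(p,\xi)$ for which $e^{Z(p,\xi)}$ and $e^{\wt Z(p,\xi)}$ both lie in $\CV$. It is locally isomorphic to $\CV\times\CV$. We claim that, for smooth $\psi$,
\begin{equation}\label{eq.visc}
\text{if $u-\psi$ has a local maximum at $p$ and $u(p)>\gamma\theta$, then $(p,\nabla\psi(p))\in\CL$.}
\end{equation}
Indeed, we can make the maximum strict by adding $|p'-p|^4$ to $\psi$. Then, along a sequence $t\to\infty$, the functions $|\wh K|e^{-t\psi}$ have maxima over a fixed ball at points that tend to $p$, and at these points $t^{-1}\log|\wh K|\to u(p)$. So $\wh{QK}/\wh K\to0$ at these points, and Lemma \ref{lem.symbol} gives the claim.

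The next lemma shows that a maximum can be moved to a generic point at little cost. Volumes on $\CV$ are measured in the coordinates $Z$.

\begin{lemma}\label{lem.contact}
Let $0<\ve,\varrho\le1$. On the ball of radius $\varrho$ about $p_0$, let $G=\sum_i(g_i(s_i)+h_i(\alpha_i))$ have first and second derivatives bounded by $C_0$. Suppose that $u-\theta G$ attains its maximum over the ball at $p_0$. Call a point of the ball \emph{high} if $u-\theta G$ is within $\ve\theta$ of this maximum there, and suppose that $u>\gamma\theta$ at all high points.

If $\theta$ is small, there is a set $Y\subset\CV$ of volume at least $c(\ve\varrho)^{2d}$, each point of which is $e^{Z(p,\xi)}$ for a high point $p$ and some $|\xi|\le C\theta$. If all $h_i$ vanish, we may also require that every tangent vector $Z$ to $\CV$ at that point satisfies
\begin{equation}\label{eq.levi}
\frac{\sin\theta}2\,\lambda(Z)-\sum_i\frac{\theta g_i''(s_i)}{1+\theta g_i''(s_i)}\,|Z_i|^2\le C\ve\theta\,|Z|^2 .
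\end{equation}
The constants and the bound on $\theta$ depend on $C_0$, but not on $p_0$, $\ve$ or $\varrho$.
\end{lemma}

\begin{proof}
\emph{Step 1: the contact set.}
Let $\psi=\theta G+\ve\theta|p-p_0|^2$. For $\eta\in\R^{4d}$ with $|\eta|\le\ve\theta\varrho/2$, every maximum of $u-\psi-\eta\cdot(p-p_0)$ over the closed ball is an interior high point $p$. By \eqref{eq.visc}, the pair $(p,\nabla\psi(p)+\eta)$ lies in $\CL$. Let $\CK\subset\CL$ be the compact set of these pairs. Regard $\eta=\xi-\nabla\psi(p)$ as a smooth map $\CL\to\R^{4d}$. The image of $\CK$ is a ball of volume $c(\ve\theta\varrho)^{4d}$.

Comparing two maxima shows that $(\eta_1-\eta_2)\cdot(p_1-p_2)\le0$ on $\CK$. So at each density point of $\CK$ we have $\delta\eta\cdot\delta p\le0$ on the tangent space of $\CL$.

\emph{Step 2: linear algebra.}
In this step the letters $p,\xi,\eta,S,T,w,Z,\wt Z$ denote the components of a tangent vector to $\CL$. Solving \eqref{eq.Z} for $S$ and $T$ gives
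\begin{equation}\label{eq.h}
\mathfrak h:=\xi\cdot p+|\xi|^2=\im(S\cdot\overline T)=\frac{\sin\theta}2\bigl(\lambda(Z)-\lambda(\wt Z)\bigr)-\cos\theta\,\re\langle\wt Z,\overline Z\rangle ,
\end{equation}
where $\xi\cdot p$ is the real scalar product. Suppose for a moment that $\theta=0$ and that the two points of $\CV$ are complex conjugate. Then $\mathfrak h=0$ by (V1), so $p=0$ implies $\xi=0$. Thus for small $\theta$ the complex linear coordinate $w=s-i\alpha$ is injective on the tangent space, except over a proper analytic subset of $\CV\times\CV$. We work at a density point of $\CK$ outside this subset.

By (V1) the tangent space is Lagrangian for $dS\wedge dw$. So $S$ is obtained from $w$ by a complex symmetric matrix, and $\re(S\cdot w)=|s|^2+\xi\cdot p$ is a pluriharmonic quadratic form. The Hessian of $\psi$ is diagonal. Let $a_i$ and $b_i$ be its entries in the directions $s_i$ and $\alpha_i$; they are $O(\theta)$. Then $\eta=-\mathsf Np$, where $\mathsf N$ is the symmetric matrix of the form
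\[
\sum_i\bigl((1+a_i)s_i^2+b_i\alpha_i^2\bigr)-\re(S\cdot w).
\]
Step 1 says that $\mathsf N\ge0$. The values of this form at $w$ and $iw$ add up to $\mathsf D=\sum(1+a_i+b_i)|w_i|^2$. So $0\le\mathsf N\le\mathsf D$, and hence $\mathsf N\mathsf D^{-1}\mathsf N\le\mathsf N$. This says that
\[
\sum_i\frac{|\eta_i|^2}{1+a_i+b_i}+\eta\cdot p\le0 .
\]
When all $b_i$ vanish, expanding shows that the left side equals $\mathfrak h-\sum a_i|S_i|^2/(1+a_i)$. In general, therefore,
\begin{equation}\label{eq.hb}
\mathfrak h-\sum_i\frac{a_i}{1+a_i}|S_i|^2\le C\max_i|b_i|\,\bigl(|Z|^2+|\wt Z|^2\bigr).
\end{equation}
If all $h_i$ vanish, then $b_i=2\ve\theta$, and taking $\wt Z=0$ gives \eqref{eq.levi}.

In all cases \eqref{eq.hb} gives $\mathfrak h\le C\theta$ on unit vectors. Replacing $\wt Z$ by $-\wt Z$ in \eqref{eq.h}, we deduce that $|\mathfrak h|\le C\theta$. This means that $\mathsf N^2-\mathsf N=O(\theta)$. The matrix $\mathsf N$ has size $4d$ and trace $2d+O(\theta)$, so $2d$ of its eigenvalues are $O(\theta)$. Thus the Jacobian of the map $\eta$ is at most $C\theta^{2d}$ almost everywhere on $\CK$.

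\emph{Step 3: volumes.}
By Steps 1 and 2 and the area formula, $\CK$ has volume at least $c(\ve\varrho)^{4d}\theta^{2d}$. Remove from $\CK$ the null set excluded in Step 2, and let $Y$ be the image of the rest in the first factor $\CV$.

Since the Hessian of $\psi$ is $O(\theta)$, the point $p$ is a Lipschitz function of $(Z,\eta)$. So for fixed $Z$, the coordinate $\wt Z$ of a point of $\CK$ lies in a ball of radius $C\ve\theta\varrho$. The volume of $\CV$ in such a ball is at most $C(\ve\theta\varrho)^{2d}$, wherever the centre is, because all translates of $\CV$ in the torus are algebraic of the same degree. By Fubini's theorem, $Y$ has volume at least $c(\ve\varrho)^{2d}$.
\end{proof}

The first application is that degenerate tetrahedra between two finite levels produce no extra growth.

\begin{prop}\label{prop.hop}
If $p$ is finite at level $j$, then $U_{ij}$ carries $p$ to $p^{(j)}$ with gain at most $2v_{ij}(p)$.
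\end{prop}

\begin{proof}
At regular points this follows from Lemma \ref{lem.flip}. In general let $p_*=(p^{(j)},p)$, let $0<\ve\le1$, and let $\gamma'=2v_{ij}(p)+\ve$. By (V3) there is a ball about $p_*$ in which $2v_{ij}<\gamma'$. Let $G$ be $C_0$ times the squared distance to $p_*$. We show that if $C_0$ is large and then $\theta$ is small, we have $u\le(\gamma'+3\ve)\theta$ on the neighbourhood $\{G\le\ve\}$ of $p_*$. This proves the proposition.

Suppose not. Since $u\le C\theta$, the function $u-\theta G$ attains its maximum over the ball in the concentric ball of half the radius, and the maximum exceeds $(\gamma'+2\ve)\theta$. Apply Lemma \ref{lem.contact} there, with $\varrho$ a quarter of the radius. The volume of $Y$ is bounded below independently of $\theta$, so $Y$ meets a fixed compact set of regular points in the ball. Thus $u>(\gamma'+\ve)\theta$ at some point within $O(\theta)$ of this compact set. For small $\theta$, this contradicts the result at regular points.
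\end{proof}

The second application is global. The range of $\theta$ in it does not depend on $R$, and the loss $2d+2$ does not depend on the number of flips.

\begin{prop}\label{prop.max}
Suppose that $K$ satisfies the relations up to slope $\gamma\in\R$, and that each regular point of $\CV$ has a neighbourhood on which $[\sup|\wh K|]\le\gamma$. Then there is $\theta_2>0$ such that
\[
\rate_\theta\sup_{|k|\le Rt}|K(k)|\le(\gamma+2d+2)\theta\qquad\text{for all $\theta<\theta_2$ and all $R$.}
\]
\end{prop}

\begin{proof}
Since $K(k)$ is a Fourier coefficient of $\wh K(k/t,\cdot)$, it suffices to prove this bound for $u$. For $0<\delta\le1$ let
\[
G=\sum_{i=1}^{2d}g(s_i),\qquad g(x)=-(1+x^2)^{-1/2}+\delta\log(1+x^2).
\]
Then $G\ge-2d$, the derivatives $g'$ and $g''$ are bounded, and $g''(x)\le-c|x|^{-3}$ for $|x|\ge2$, all uniformly in $\delta$. We will show that $u-\theta G\le(\gamma+2d+2)\theta$ for $\theta$ below a bound independent of $\delta$. Letting $\delta\to0$ then finishes the proof.

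Suppose that this inequality fails. As $G$ tends to infinity with $|s|$, the function $u-\theta G$ has a maximum at some point $p_0$. At all high points we have $u>(\gamma+1)\theta$, so Lemma \ref{lem.contact} applies.

We first bound $R_0=|s(p_0)|$ independently of $\theta$ and $\delta$. Consider the area form
\[
\nu=\frac{|dz|^2}{|z|\,|1+z|\,(1+|z|)}
\]
on $\BP^1$. Its density with respect to spherical area is in $L^{3/2}$. Let $\vartheta$ be the sum of the pullbacks of $\nu$ to $\CV$ by the $2d$ coordinates and by the functions $y_e$ of all the flips. By (V2) we have $|\lambda|\le C\vartheta$. Also $|Z_i|^2\le C\vartheta(Z)$ at points where $|s_i|\le2$.

Assume that $R_0$ is large, and take $\varrho=1$ and $\ve=c'R_0^{-3}$ with $c'$ small. Then \eqref{eq.levi} gives $\vartheta(Z)\ge cR_0^{-3}|Z|^2$ for all tangent vectors at the regular points of $Y$. Hence
\begin{equation}\label{eq.lower}
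\int_Y\vartheta^d\ge cR_0^{-9d}.
\end{equation}
On the other hand, at each point of $Y$ some coordinate, or the inverse of one, has modulus at least $e^{cR_0}$. Call this function $X$. The form $\vartheta^d$ is a finite sum of pullbacks of the product measure $\nu^{\otimes d}$ by rational maps from $\CV$ to $(\BP^1)^d$. Only generically finite maps contribute. For such a map, $X$ satisfies an algebraic equation over $(\BP^1)^d$. Where $|X|\ge e^{cR_0}$, the leading coefficient of this equation has norm at most $Ce^{-cR_0}$. That set has spherical measure at most $Ce^{-cR_0}$, with a smaller $c$. H\"older's inequality now gives $\int_Y\vartheta^d\le Ce^{-cR_0}$. Together with \eqref{eq.lower}, this bounds $R_0$.

Now apply Lemma \ref{lem.contact} again, with $\ve=\varrho=1$. The set $Y$ lies in a fixed compact set and its volume is bounded below, so it meets a fixed compact set of regular points. Thus $u>(\gamma+1)\theta$ at some point within $O(\theta)$ of that set. For small $\theta$, this contradicts the hypothesis.
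\end{proof}

\section{The growth of $H^\ell$}\label{sec.power}

Let $n_0$ be the order of the permutation that $\varphi$ induces on the punctures. Fix a compact neighbourhood $\CN_1$ of $y^*$ on which all flips of the next $n_0$ periods and of the previous $n_0$ periods are regular. From now on we assume that $\overline\CN$ lies in the interior of $\CN_1$. We also fix an open neighbourhood $\CN'$ of $y^*$ whose closure lies in $\CN$.

\begin{lemma}\label{lem.proper}
Fix levels $i$ and $j$. There are $c'>0$ and a finite list of relations with the following property. For each $R$ there is $R'$ such that, if a point $p$ of level $i$ has $|s|\le R$, and a point $p'$ of level $j$ has $y(p')\in\CN_1$ and $|s'|\ge R'$, then some relation in the list has residual at least $c'$ at $(p',p)$. This holds for all small $\theta\ge0$, in a range independent of $R$. If $j\equiv i\pmod{n_0}$, then $\CN_1$ may be replaced by any compact set.
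\end{lemma}

\begin{proof}
Choose $j'\equiv i\pmod{n_0}$ with $j\le j'<j+n_0$. Take the relations of the variables of levels $i$ and $j'$, and suppose that all their residuals are less than $c'$. We bound $s'$ in terms of $R$.

The relations of the frozen variables bound the frozen coordinates of $s'$. The shear coordinates of $p'$ are bounded too, so the remaining part of $s'$ is within bounded distance of a peripheral vector $(x_u+x_{u'})$. The exchange relations are homogeneous for the grading of arcs by their ends. So if $P$ is the variable of an arc with ends $u,u'$, then every monomial of $P^{(j)}$ has modulus comparable to $\exp(-\frac12(x_u+x_{u'})\cos\theta)$ at $p'$.

Corresponding edges of $\tau_i$ and $\tau_{j'}$ have the same ends $u,u'$. The variable of the first is bounded away from zero at $p$, so its relation bounds $x_u+x_{u'}$ from above. The variable of the second is bounded at $p$. At level $j$ it is a monomial times a polynomial in $y$ with no zeros near $\CN_1$. So if $c'$ is small, its relation bounds $x_u+x_{u'}$ from below. The sums $x_u+x_{u'}$ over the edges of a triangulation determine $x$, so $x$ is bounded. If $j'=j$, the polynomial is $1$, which gives the last statement.
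\end{proof}

We use this lemma in two ways. By Lemma \ref{lem.ell}, the coefficients $(g_{p'},U_{ij}g_p)$ at such pairs are negligible, with constants independent of $R$. At $\theta=0$ the lemma gives the following criterion.
\begin{enumerate}
\item[(F)] Suppose that regular points $p_n$ tend to $p$, and that $y(p_n^{(j)})$ stays in $\CN_1$, or in any compact set when $j\equiv i\pmod{n_0}$. Then $p$ is finite at level $j$.
\end{enumerate}

\begin{lemma}\label{lem.noether}
There is $m$ such that every point, of any level, is finite at one or more of any $m$ consecutive levels.
\end{lemma}

\begin{proof}
The union of the open sets $\CR_j$ with $j\equiv i\pmod{n_0}$ is a finite union, because $\CR$ is Noetherian. It is also invariant under $\varphi^{n_0}$. So for some $m$ it equals the union over those $j\equiv i$ in any interval of length $m$. A point $p$ of level $i$ defines a framed local system in $\CR_i$, which therefore lies in $\CR_j$ for some such $j$. If regular points $p_n$ tend to $p$, then their shear coordinates at level $j$ converge, and (F) applies.
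\end{proof}

\begin{lemma}\label{lem.local}
There are $c_*,C_*>0$, independent of $i$ and $j$, such that every point $p$ of level $i$ has a neighbourhood $O_1$ with
\[
\Bigl[\sup_{p_1\in O_1}\|H_{ij}g_{p_1}\|\Bigr]\le(2V-c_*)(j-i)+C_* .
\]
The same holds for the adjoint $H_{ij}^*$ at points of level $j$.
\end{lemma}

\begin{proof}
Let $i=j_0<\dots<j_n\le j$ be the levels at which $p$ is finite. Then $j-j_n<m$ by Lemma \ref{lem.noether}, so the factors of $H_{ij}$ beyond level $j_n$ add only a constant to the slope.

Suppose that $j_a<h<j_{a+1}$. We claim that $\Pi_hU_{j_ah}g_{p_1}$ is negligible for $p_1$ near $p^{(j_a)}$. By \eqref{eq.Picoh}, only points $p'$ with $y(p')\in\CN_1$ matter. Lemma \ref{lem.proper} disposes of those outside a compact set. Some variable of level $h$ vanishes at $p$, and the residual of its relation is bounded below on that compact set. Lemma \ref{lem.ell} now proves the claim.

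So, up to negligible terms, $H_{ij_n}$ acts near $p$ as the product of the operators $U_{j_aj_{a+1}}(1-\Pi_{j_a})$. If $y(p^{(j_a)})\in\CN$ for some $a<n$, the result is negligible. Otherwise Proposition \ref{prop.hop} bounds the gain by $2v_{ij_n}(p)$.

The points at which $f$ is injective are dense, as they form the complement of countably many proper subvarieties. In the remaining case, (F) shows that such points close to $p$ avoid $\CN'$ at all levels from $i$ to $j_n-1$. Proposition \ref{prop.gap} and (V3) give $v_{ij_n}(p)\le(V-c)(j_n-i)+C$, as required.

All the estimates used are bounds on matrix coefficients, and $\CV$ is also the graph of the inverse mutations. So the same proof, with the order of the levels reversed, applies to the adjoint.
\end{proof}

\begin{prop}\label{prop.power}
There is a constant $C^*$ with the following property. For each $\ell$ there is $\theta_3>0$ such that
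\[
\rate_\theta\sup_{|k|,|k'|\le Rt}|H^\ell(k',k)|\le\bigl((2V-c_*)\ell+C^*\bigr)\theta\qquad\text{for all $\theta<\theta_3$ and all $R$.}
\]
\end{prop}

\begin{proof}
We apply Proposition \ref{prop.max} to $H_{0\ell}$. Lemma \ref{lem.local} gives the bound at regular points. It remains to show that $H_{0\ell}$ satisfies the relations up to slope $(2V-c_*)\ell+C$, with $C$ independent of $\ell$.

Our operators are equivariant under translation by integer vectors in the kernel of $\wt B^T$. Modulo these translations, the set $\{p:y(p)\in\CN_1\}$ is compact. So the bounds of Lemma \ref{lem.local} hold uniformly on this set.

Fix $R$, and choose $R\ll R_0\ll R_1\ll\dots\ll R_{\ell-1}$. Let $\Pi_j^\flat=\chi_j(k/t)\Pi_j$, where $\chi_j$ is the smoothed cutoff of the ball of radius $R_j$. Define $H^\flat_{ij}$ with $\Pi^\flat$ in place of $\Pi$. When these products are expanded, consecutive factors $\Pi^\flat_i$ and $\Pi^\flat_j$ are separated by $U_{ij}$. So by Lemma \ref{lem.proper} and \eqref{eq.Picoh}, we can choose the radii such that $\Pi_j^\flat$ and $\Pi_j$ are interchangeable, up to negligible terms, in the following situations:
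\begin{itemize}
\item in a product applied to a basis vector $\delta_k$ with $|k|\le(R+1)t$;
\item in a product applied to a coherent state of level $i<j$ with $|s|\le R_i+1$.
\end{itemize}
Here and below, the negligible bounds are independent of $R$.

Each $\Pi_j^\flat$ takes bounded functions to functions with Gaussian decay, which lie in $\CS_j$. So Lemma \ref{lem.rel} gives, for each cluster variable $P$,
\[
P^{(\ell)}H^\flat_{0\ell}\delta_k-H^\flat_{0\ell}P^{(0)}\delta_k=-\sum_{j=0}^{\ell-1}H^\flat_{j+1,\ell}\,U_{j,j+1}\,\bigl(P^{(j)}\Pi_j^\flat-\Pi_j^\flat P^{(j)}\bigr)\,H^\flat_{0j}\delta_k .
\]
Consider the coefficients of the commutator between two coherent states. If both points satisfy $y\in\CN_1$ and $|s|\le R_j+1$, the coefficient is bounded by a power of $t$. The other coefficients are negligible in total, since their Gaussian decay dominates the factor $e^{C|s|}$ that comes from $P^{(j)}$.

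We may now remove the symbols $\flat$ on both sides of the commutator and apply Lemma \ref{lem.local} twice, once to $H_{0j}^*$ and once to $H_{j+1,\ell}$. The factor $U_{j,j+1}$ is regular on $\CN_1$ and has bounded gain. So each term of the sum has slope at most $(2V-c_*)\ell+C$, uniformly in $R$. The relations for $\wt A$ are treated in the same way.
\end{proof}

\section{From powers to the trace}\label{sec.trace}

In this section $\ell$ and $\theta$ are fixed, and we return to the lattice $\Z^E$. Suppose that $\rho\ge0$ and that
\begin{equation}\label{eq.hyp}
\rate_\theta\sup_{|k|,|k'|\le Rt}|H^\ell(k',k)|\le\rho\qquad\text{for all }R .
\end{equation}
The decay in \eqref{eq.decay} is felt only when $|k|$ has order $t^2$. So we must first extend \eqref{eq.hyp} to all weights.

\begin{lemma}\label{lem.extend}
For $\beta>0$, let $F(k',k)=H^\ell(k',k)\,e^{-\beta|(k',k)|_1/t}$. Then $\rate_\theta\sup|F|\le\rho$.
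\end{lemma}

\begin{proof}
Expand $H^\ell$ into products of flip operators and factors $\Pi$, and use \eqref{eq.series} for each flip. Then $F$ is a sum over paths of weights and over one integer $l$ for each flip. The moduli of the terms, summed also over $(k',k)$, add up to at most $e^{Ct}$. By \eqref{eq.series} and \eqref{eq.Pi}, this remains true if we multiply each term by
\[
\exp\Bigl(\frac ct\sum_{\text{flips}}\bigl(l^2+(2l+b)a\bigr)+\frac ct\sum_{\Pi}\bigl(|k''-k'''|^2+|B^Tk'''|^2\bigr)\Bigr),
\]
where $k'''$ and $k''$ are the weights before and after a factor $\Pi$.

Let $L$ be a large number. Up to an error $e^{-t}$, we may keep only the terms in which $|k''-k'''|$ and $|B^Tk'''|$ are at most $Lt$ at each $\Pi$, and in which each flip is of one of two kinds:
\[
\text{\emph{short}: }\ a,l\le Lt,\qquad\qquad\text{\emph{long}: }\ a>Lt\ \text{ and }\ 2l+b\le Ct/L .
\]
Here $C$ does not depend on $L$. Let $F_L$ be the sum of these terms.

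Group the terms by fixing the following data: the numbers $l$ and $b$ and the ordering of the triple $(n,0,m)$ at each flip; the number $a$ at each short flip; the vectors $k''-k'''$ and $B^Tk'''$ at each $\Pi$; and the signs of the coordinates of $(k',k)$. The paths in a group are the lattice points of a pointed polyhedron. The linear parts of its inequalities come from a fixed finite list, and the constant terms are $O(Lt)$.

Let $w$ be the primitive generator of an extreme ray of its recession cone, and let $\partial w$ be the corresponding change in $(k',k)$. By \eqref{eq.series}, adding $w$ to a path multiplies the term by
\[
\pm q^{h/2}e^{-\beta|\partial w|_1/t},\qquad h\in\Z,\quad0\le h\le C(1+t/L).
\]
This factor depends only on $w$ and on the group. Its modulus is less than one, because the sum converges.

Write $\mathsf T$ for translation. Applying $\prod_w(1-\mathsf T^w)$ to the indicator function of the polyhedron gives a function supported within $O(Lt)$ of the origin. Indeed, at a point further out, all the nearby facets are parallel to some extreme ray, and the factor of that ray gives zero. Now let $\Delta$ be the product of the operators
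\[
1\pm q^{h/2}e^{-\beta|\partial w|_1/t}\,\mathsf T^{\partial w},
\]
taken over both signs, over all $h$ in the above range, and over the finitely many possible $w$ with $\partial w\ne0$. After summing over paths, a ray with $\partial w=0$ contributes only a non-zero scalar factor. We conclude that $\Delta F_L$ is supported within $O(Lt)$ of the origin.

On $\ell^\infty$, both $\Delta$ and $\Delta^{-1}$ have norm at most $\prod_h\bigl(2/(1-e^{-c(h+1)/t})\bigr)^C$. The rate $\ve$ of this product tends to zero as $L\to\infty$. The operator $\Delta$ only involves translations of length $O(t)$. So \eqref{eq.hyp} bounds the rate of $\sup|\Delta F_L|$ by $\rho+\ve$, and hence the rate of $\sup|F_L|$ by $\rho+2\ve$.
\end{proof}

\begin{lemma}\label{lem.spectral}
$\rate_\theta\Tr_0H\le\rho/\ell$.
\end{lemma}

\begin{proof}
Write $\Z^E=\CP\oplus\mathcal Q$. For a $\varphi$-invariant unitary character $\chi$ of $\CP$, define
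\[
H_\chi(k',k)=\sum_{v\in\CP}\chi(v)H(k'+v,k),\qquad k,k'\in\mathcal Q .
\]
Then $(H_\chi)^\ell=(H^\ell)_\chi$, and $\Tr_0H$ is the average of $\Tr H_\chi$ over these characters. The estimates below are uniform in $\chi$.

Let $i_\pm$ be the intersection numbers with the two invariant measured foliations of $\varphi$. They are continuous and homogeneous on $\mathcal Q\otimes\R$, and their sum is positive away from the origin. The map $\Phi$ multiplies $i_+$ by the dilatation and $i_-$ by its inverse \cite{FLP}. Put $f=i_+-i_-$. By compactness of the unit sphere, for $n=1$ and $n=\ell$ we have
\begin{equation}\label{eq.escape}
f(k')-f(k)+C|k'+v-\Phi^nk|\ge c(|k|+|k'|+|v|).
\end{equation}

For small $\beta'>0$ let $X=e^{-\beta'f/t}H_\chi e^{\beta'f/t}$. This matrix has the same diagonal as $H_\chi$. By \eqref{eq.decay} and \eqref{eq.escape},
\[
|X(k',k)|\le\exp\bigl(Ct-c\beta'(|k|+|k'|)/t\bigr).
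\]
So we may truncate $X$ to $|k|,|k'|\le t^3$. This changes $\Tr X$ and $X^\ell$ by quantities of rate $-\infty$. The truncated matrix has size at most $t^C$, and each of its eigenvalues is bounded by $\|X^\ell\|^{1/\ell}$. Hence $\rate_\theta\Tr X\le\ell^{-1}\rate_\theta\|X^\ell\|$.

Let $0<\ve<1$. We bound $H^\ell(k'+v,k)$ by the geometric mean of the bounds in Lemma \ref{lem.extend} and \eqref{eq.decay}, with weights $1-\ve$ and $\ve$. Choose $\beta\ll\beta'\ll\ve$. Then \eqref{eq.escape} gives
\[
|X^\ell(k',k)|\le\exp\bigl(t(\rho+C\ve+o(1))-c\beta'(|k|+|k'|)/t\bigr).
\]
So $\rate_\theta\|X^\ell\|\le\rho+C\ve$, and $\ve$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.rem}]
We may assume that $c_*<2V$. Choose $\ell>C^*/c_*$. Proposition \ref{prop.power} and Lemma \ref{lem.spectral} give $[\Tr_0H]\le2V-c_*+C^*/\ell<2V$.
\end{proof}

\section{The contribution of the complete structure}\label{sec.geo}

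In this section we prove Theorem \ref{thm.geo}.

\subsection{Localisation}

We have
\[
\Tr_0(U\Pi)=\sum\Pi(k^0,k^N)\prod_{j=1}^N\KD(m_j,n_j),
\]
where the sum is over paths of weights $k=(k^0,\dots,k^N)$ modulo $\CP^\varphi$. These paths form a lattice of rank $E+N-r$. Write $\Pi(k^0,k^N)$ as a Fourier integral over $\beta\in\BT^E$. Write $\KD(m_j,n_j)$ as the Fourier coefficient of $\Psi(m_j,e^{i\alpha_j})$. By exchanging $b^+$ and $b^-$ where necessary, we may assume that each $|x_j|$ is at most $1$ at the complete structure.

By \eqref{eq.Picoh} and Lemma \ref{lem.flip}, the coherent states that survive $\Pi$ stay close to the complete structure during the $N$ flips. So we may multiply each $\Psi$ by a smoothed cutoff to a small neighbourhood of the geometric value of $(m_j/t,\alpha_j)$. This changes the operator by a negligible amount. By \eqref{eq.decay} only $t^C$ diagonal entries matter, so the trace also changes by a negligible amount.

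On these neighbourhoods \eqref{eq.EM} holds. Shifting the contour of $\alpha_j$ shows that a path is negligible unless $n_j/t$ is close to $-2\log|1+x_j|$. The factor $\Pi$ likewise forces $(k^0-k^N)/t$ to be small and $B^Tk^N/t$ to be close to its geometric value. Modulo the span of $\CP^\varphi$, these conditions confine $k/t$ to a small ball, so we may insert a smoothed cutoff for this ball too. All these neighbourhoods shrink with $\CN$.

Now apply Poisson summation, and put $\sigma=k/\kappa$. We obtain integrals whose exponential factor is $e^{i\kappa\CF}$, where
\[
i\CF=\sum_j\bigl(\Li_2(-x_j)-\Li_2(-\wt x_j)-i\alpha_jn_j(\sigma)\bigr)+i\beta\cdot(\sigma^0-\sigma^N)+2\pi i\,\nu\cdot\sigma .
\]
Here $\nu$ lies in the dual lattice, and $x_j,\wt x_j=e^{-m_j(\sigma)/2\pm i\alpha_j}$. The function $\CF(\sigma,\alpha,\beta)$ is holomorphic and independent of $\kappa$, and it is real for real arguments.

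\subsection{The critical point}

Consider a real critical point of $\CF$, and give the $j$th tetrahedron the shape $-\wt x_j$. (If $b^\pm$ were exchanged, the shape is the inverse of the complex conjugate of this.) The equations for $\beta$ say that the path closes up, so that $\sigma$ is a weight on the edges of $\CT$. The equation for $\alpha_j$ says that $|1+x_j|=e^{-n_j(\sigma)/2}$. Thus the moduli of the shape parameters are those of decorated ideal tetrahedra with edge lengths $-\sigma$. In particular, the holonomies of all edges and all peripheral curves have modulus one.

The derivatives of the $j$th term of $\CF$ with respect to the weights of the three pairs of opposite edges are $-\alpha_j$, $\arg(1+x_j)$ and $\alpha_j-\arg(1+x_j)$. These are the dihedral angles, with $\pi$ subtracted at the top and bottom edges. So the equations for $\sigma$ determine $\beta$, and they say that the angle sum at each edge is a multiple of $2\pi$ prescribed by $\nu$. The complete structure, with any choice of cusp sections, therefore gives a critical point for exactly one $\nu$. For all other $\nu$ the gradient of $\CF$ is bounded away from zero on our neighbourhood.

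At the critical point we have $\sigma\cdot\partial_\sigma\CF=0$. Subtracting this expression from $\CF$ removes the terms that are linear in $\sigma$, and gives
\[
\CF=2\sum_j\bigl(\im\Li_2(-x_j)+\log|x_j|\arg(1+x_j)\bigr)=2\sum_jD(-x_j)=-2V .
\]

\begin{lemma}
This critical point is non-degenerate.
\end{lemma}

\begin{proof}
A vector in the kernel of the Hessian gives a first-order deformation of the shapes. It satisfies the gluing equations, and all its peripheral holonomies have modulus one. By developing, we get a first-order deformation of the representation of $\Gamma$, together with an equivariant map $f\colon\CC\to\BP^1$.

A peripheral element fixes a point $f(x)$ and has eigenvalue $\pm1$ at the complete structure. So its trace is constant to first order. By infinitesimal rigidity, a class in $H^1(\Gamma;\mathfrak{sl}_2)$ that preserves all peripheral traces is zero \cite[App.~B]{BP}. After conjugating, we may assume that the representation is not deformed.

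Choose a coordinate in which $x=0$, so that its stabiliser acts by $z\mapsto z/(1+\omega z)$ with $\omega$ in a lattice of $\C$. If $f(x)$ moves with velocity $a$, then the logarithm of the holonomy of $\omega$ has velocity $-2\omega a$. Its real part vanishes for all $\omega$ in the lattice, so $a=0$.

Hence the shapes do not vary, and neither do the $\alpha_j$ or $\beta$. The variation of $\sigma^0$ lies in the kernel of $B$ and is invariant under $\varphi$. So it vanishes modulo the span of $\CP^\varphi$.
\end{proof}

\subsection{The saddle point method}

Take $\CN$ so small that this is the only critical point in our neighbourhood. In the real variables $(k/t,\alpha,\beta)$, the phase is $t\,e^{i\theta}\CF(e^{-i\theta}k/t,\alpha,\beta)$. This is $t$ times a holomorphic perturbation of $\CF$ of size $O(\theta)$. The smoothed cutoffs are entire functions, bounded by $e^{Ct|\im(\cdot)|^2}$. They equal $1+O(e^{-ct})$ on a complex neighbourhood of the critical point, and they are exponentially small near the boundary of a slightly larger real neighbourhood, to which we restrict the integrals.

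Push the contour by $i\ve\nabla\CF$, with $\ve$ small and fixed. At $\theta=0$ the phase then contributes a factor $e^{-ct\ve|\nabla\CF|^2}$, while the cutoffs contribute at most $e^{Ct\ve^2|\nabla\CF|^2}$. So for small $\theta$ the integrand is negligible outside a small neighbourhood of the critical point. For the other frequencies $\nu$, a shift of fixed length in the direction of the gradient shows that their total contribution is negligible.

Near the critical point the usual saddle point expansion applies. The change of variables $k=\kappa\sigma$ contributes $\kappa^{E+N-r}$. The Gaussian integral in $2E+2N-r$ variables contributes a non-zero constant times $\kappa^{-(E+N-r/2)}$. The amplitude in \eqref{eq.EM} has an expansion in $1/\kappa$ with leading term $1$. Therefore
\[
\Tr_0(U\Pi)\sim\kappa^{-r/2}e^{-2i\kappa V}(c_0+c_1\kappa^{-1}+\cdots),\qquad c_0\ne0 .
\]
This proves Theorem \ref{thm.geo}, and with it Theorem \ref{thm.main}. \qed

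\begin{thebibliography}{GHHR16}

\bibitem[Ago08]{Ag}
I.~Agol, \emph{Criteria for virtual fibering}, J. Topol. \textbf{1} (2008), 269--284.

\bibitem[BZ05]{BZ}
A.~Berenstein and A.~Zelevinsky, \emph{Quantum cluster algebras}, Adv. Math. \textbf{195} (2005), 405--455.

\bibitem[BP01]{BP}
M.~Boileau and J.~Porti, \emph{Geometrization of 3-orbifolds of cyclic type}, Ast\'erisque \textbf{272} (2001).

\bibitem[BBI13]{BBI}
M.~Bucher, M.~Burger and A.~Iozzi, \emph{A dual interpretation of the Gromov--Thurston proof of Mostow rigidity and volume rigidity for representations of hyperbolic lattices}, Trends in harmonic analysis, Springer, 2013, pp.~47--76; arXiv:1205.1018.

\bibitem[CC95]{CC}
L.~Caffarelli and X.~Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc., 1995.

\bibitem[CIL92]{CIL}
M.~Crandall, H.~Ishii and P.-L.~Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. \textbf{27} (1992), 1--67.

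\bibitem[DGG13]{DGG}
T.~Dimofte, D.~Gaiotto and S.~Gukov, \emph{3-manifolds and 3d indices}, Adv. Theor. Math. Phys. \textbf{17} (2013), 975--1076.

\bibitem[FLP79]{FLP}
A.~Fathi, F.~Laudenbach and V.~Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque \textbf{66--67} (1979).

\bibitem[FRS08]{FRS}
F.~Faure, N.~Roy and J.~Sj\"ostrand, \emph{Semi-classical approach for Anosov diffeomorphisms and Ruelle resonances}, Open Math. J. \textbf{1} (2008), 35--81.

\bibitem[FG06]{FG}
V.~Fock and A.~Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES \textbf{103} (2006), 1--211.

\bibitem[FST08]{FST}
S.~Fomin, M.~Shapiro and D.~Thurston, \emph{Cluster algebras and triangulated surfaces. I}, Acta Math. \textbf{201} (2008), 83--146.

\bibitem[GT24]{GT}
D.~Gaiotto and J.~Teschner, \emph{Schur quantization and complex Chern--Simons theory}, arXiv:2406.09171.

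\bibitem[GKLP14]{GKLP}
D.~Gang, E.~Koh, S.~Lee and J.~Park, \emph{Superconformal index and 3d-3d correspondence for mapping cylinder/torus}, J. High Energy Phys. (2014), no.~1, 063.

\bibitem[GHHR16]{GHHR}
S.~Garoufalidis, C.~Hodgson, N.~Hoffman and J.~H.~Rubinstein, \emph{The 3D-index and normal surfaces}, Illinois J. Math. \textbf{60} (2016), 289--352; arXiv:1604.02688.

\bibitem[GHRS15]{GHRS}
S.~Garoufalidis, C.~Hodgson, J.~H.~Rubinstein and H.~Segerman, \emph{1-efficient triangulations and the index of a cusped hyperbolic 3-manifold}, Geom. Topol. \textbf{19} (2015), 2619--2689; arXiv:1303.5278.

\bibitem[GK19]{GK}
S.~Garoufalidis and R.~Kashaev, \emph{A meromorphic extension of the 3D index}, Res. Math. Sci. \textbf{6} (2019); arXiv:1706.08132.

\bibitem[GW22]{GW}
S.~Garoufalidis and C.~Wheeler, \emph{Periods, the meromorphic 3D-index and the Turaev--Viro invariant}, arXiv:2209.02843.

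\bibitem[GZ23]{GZ}
S.~Garoufalidis and D.~Zagier, \emph{Knots and their related $q$-series}, SIGMA \textbf{19} (2023), 082; arXiv:2304.09377.

\bibitem[Gu\'e06]{Gu}
F.~Gu\'eritaud, \emph{On canonical triangulations of once-punctured torus bundles and two-bridge link complements}, with an appendix by D.~Futer, Geom. Topol. \textbf{10} (2006), 1239--1284.

\bibitem[HKS21]{HKS}
C.~Hodgson, A.~Kricker and R.~Siejakowski, \emph{On the asymptotics of the meromorphic 3D-index}, arXiv:2109.05355.

\bibitem[LF16]{LF}
D.~Labardini-Fragoso, \emph{Quivers with potentials associated to triangulated surfaces, part IV: removing boundary assumptions}, Selecta Math. \textbf{22} (2016), 145--189; arXiv:1206.1798.

\bibitem[Lev96]{Le}
B.~Ya.~Levin, \emph{Lectures on entire functions}, Amer. Math. Soc., 1996.

\bibitem[NY99]{NY}
W.~Neumann and J.~Yang, \emph{Bloch invariants of hyperbolic 3-manifolds}, Duke Math. J. \textbf{96} (1999), 29--59.

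\bibitem[Sj\"o82]{Sj}
J.~Sj\"ostrand, \emph{Singularit\'es analytiques microlocales}, Ast\'erisque \textbf{95} (1982).

\bibitem[Thu80]{Th}
W.~Thurston, \emph{The geometry and topology of three-manifolds}, lecture notes, Princeton, 1980.

\bibitem[Wis21]{Wi}
D.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud., vol.~209, Princeton Univ. Press, 2021.

\end{thebibliography}

\end{document}
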